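\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\step}[1]{\par\medskip\noindent{\bf (#1)}}

\begin{document}
\frenchspacing

\title{Self-similar blow-up for the Muskat flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 35R35, 35B44, 35C06; Secondary: 35K55, 76S05, 80A22}
\keywords{Muskat problem, Mullins--Sekerka problem, surface tension, phase transition, self-similar solution, curvature blow-up}

\begin{abstract}
We study the Muskat flow with surface tension in three dimensions, with and without phase transition. It is shown that the curvature of a smooth closed interface can blow up in finite time while the interface remains a uniformly bi-Lipschitz image of a sphere. A bud drains into the main body of fluid and leaves a conical point behind. The singularity is modeled on an exactly self-similar solution, which consists of a sphere joined to a flat cone by a small catenoidal neck. With phase transition, and hence for the two-phase Mullins--Sekerka flow, this happens whenever the conductivity of the outer phase is sufficiently small relative to that of the inner one. Without phase transition it happens for a suitable ratio of the viscosities.
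\end{abstract}
\maketitle

\section{Introduction}
The motion of an interface between two fluids filling a porous medium has been studied since the work of Muskat \cite{Mus34}. We consider the case where it is driven by surface tension alone.

Let $\Omega\subset\R^3$ be a bounded smooth domain. The first fluid occupies $\Omega_1(t)\subset\subset\Omega$, and the second one the remaining part $\Omega_2(t)$. The interface $\Gamma(t)=\partial\Omega_1(t)$ has outer unit normal $\nu$, normal velocity $V$, and mean curvature $H={\rm div}_\Gamma\nu$. Thus $H=2$ on the unit sphere, which is opposite to the sign used in \cite{PrSi16a}. By Darcy's law the velocities are $-k_i\nabla\pi_i$, where $k_i$ is permeability divided by viscosity. The pressures $\pi_i$ are harmonic, there is no flux through $\partial\Omega$, and $\pi_1-\pi_2=\sigma H$ on $\Gamma(t)$.

Without phase transition the interface moves with both fluids. Setting $u_i=\pi_i/\sigma$ and $\eta=k_1/k_2$ and rescaling time, one arrives at the {\em Muskat flow}
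\begin{equation}\label{M}
\begin{aligned}
\Delta u_i&=0\ \ \text{in }\Omega_i(t), & \partial_\nu u_2&=0 &&\text{on }\partial\Omega,\\
u_1-u_2&=H, & \partial_\nu u_2&=\eta\,\partial_\nu u_1 &&\text{on }\Gamma(t),\\
V&=-\partial_\nu u_1 &&&&\text{on }\Gamma(t).
\end{aligned}
\end{equation}
With phase transition the densities $\varrho_1\ne\varrho_2$ enter through $\pi_1/\varrho_1=\pi_2/\varrho_2$ and the mass balance $(\varrho_2-\varrho_1)V=\varrho_1k_1\partial_\nu\pi_1-\varrho_2k_2\partial_\nu\pi_2$. Setting $u_i=(\varrho_1-\varrho_2)\pi_i/(\sigma\varrho_i)$ and $\ep=\varrho_2^2k_2/(\varrho_1^2k_1)$, one arrives at the {\em Muskat flow with phase transition}
\begin{equation}\label{MT}
\begin{aligned}
\Delta u_i&=0\ \ \text{in }\Omega_i(t),\qquad \partial_\nu u_2=0 &&\text{on }\partial\Omega,\\
u_1&=u_2=H &&\text{on }\Gamma(t),\\
V&=-\partial_\nu u_1+\ep\,\partial_\nu u_2 &&\text{on }\Gamma(t).
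\end{aligned}
\end{equation}
This is also the two-phase Mullins--Sekerka problem with conductivity ratio $\ep$. Small values of $\ep$ correspond, for instance, to a dense phase surrounded by a light one.

Pr\"uss and Simonett \cite{PrSi16a} proved that both flows are locally well-posed, and that a solution converges to a union of spheres if it stays bounded in a suitable norm and satisfies a uniform ball condition. They name two possible obstructions to global existence: loss of regularity, and degeneration of the geometry, such as a change of topology or contact with $\partial\Omega$. We show that regularity can be lost although no contact occurs, no component disappears, and the topology is the same up to and including the singular time. The first theorem provides the singularity model. We write $x=(y,z)\in\R^2\times\R$ and $r=|y|$.

\begin{theorem}\label{thm1}
There are $\ep_0,\delta_0>0$ and $0<\eta_-<\eta_+$ with the following property. Consider either
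\begin{itemize}
\item problem \eqref{MT} with any $0<\ep\le\ep_0$, and put $\delta=\ep\log(1/\ep)$, or
\item any $0<\delta\le\delta_0$, and problem \eqref{M} with a suitable $\eta=\eta(\delta)\in[\eta_-,\eta_+]$.
\end{itemize}
Then there are a number $\lambda\asymp\delta$ and a smooth, properly embedded surface of revolution $\Sigma\subset\R^3$, diffeomorphic to $\R^2$, such that:
\begin{enumerate}
\item[{\bf (a)}] $(-3\lambda t)^{1/3}\Sigma$, $t<0$, is a solution in $\Omega=\R^3$, with $u_i=O(1/|x|)$ at infinity.
\vspace{1mm}
\item[{\bf (b)}] Outside a compact set, $\Sigma$ is a graph $z=cr+O(r^{-7/4})$ with $-c\asymp\delta$.
\vspace{1mm}
\item[{\bf (c)}] As $\delta\to0$, $\Sigma$ tends locally to the union of the plane $z=0$ and the unit sphere resting on it at the origin. The two are joined by a neck of radius $a\asymp\delta$, which tends to a catenoid when magnified by $1/a$.
\end{enumerate}
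\end{theorem}

The second theorem says that closed interfaces develop this singularity.

\begin{theorem}\label{thm2}
Let $\ep$, respectively $\eta$, be as in Theorem~\ref{thm1}, and let $\Omega$ be any bounded smooth domain. There is a smooth embedded sphere $\Gamma_0\subset\Omega$ whose evolution $\Gamma(t)$ has a finite maximal existence time $T$ and, for some $x_0\in\Omega$, satisfies:
\begin{enumerate}
\item[{\bf (a)}] $(3\lambda(T-t))^{-1/3}(\Gamma(t)-x_0)\to\Sigma$ in $C^4_{loc}$ as $t\to T$, and the largest principal curvature in absolute value is comparable to $(T-t)^{-1/3}$.
\vspace{1mm}
\item[{\bf (b)}] $\Gamma(t)$ converges to a Lipschitz surface $\Gamma(T)\subset\Omega$, in the Hausdorff distance and in $C^4$ away from $x_0$. The tangent cone of $\Gamma(T)$ at $x_0$ is $\{z=cr\}$.
\vspace{1mm}
\item[{\bf (c)}] $\Gamma(t)=\Phi_t(\Gamma_0)$ for $0\le t\le T$, where the $\Phi_t$ are bi-Lipschitz homeomorphisms of $\bar\Omega$ with constants independent of $t$.
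\end{enumerate}
\end{theorem}

In particular, a uniform chord-arc or bi-Lipschitz bound is not a continuation criterion for these flows. For \eqref{M} the viscosity ratio is produced by the proof, and we do not know whether the ratios $\eta(\delta)$ fill an interval. We make no claim of stability. In fact, we expect these solutions to lie on the threshold between absorption of a bud and its detachment.

The mechanism is the following. The bud loses volume at a rate proportional to the conductance $\cC$ between the bud and the bulk, and the neck pulls it towards the bulk with the force $2\pi a$. It keeps resting on the plane while it shrinks if, to leading order,
\begin{equation}\label{balance}
4\pi\lambda=2\cC,\qquad 2\pi a=(16\pi/3+\eta B)\lambda .
\end{equation}
Here $B>0$ is an explicit number, and $\eta=0$ for \eqref{MT}. The conductance of the neck alone is less than $3\pi a/4$, so that the pull is too strong. In \eqref{MT} the balance is restored by conduction across the narrow gap between bud and bulk, and in \eqref{M} by the resistance of the outer fluid.

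\medskip
For well-posedness and stability in the presence of surface tension we refer to \cite{EsSi98,PrSi16a,PrSi16}, and for rough graphs to Nguyen \cite{Ngu20} and Chen, Hu and Nguyen \cite{CHN26}. Much less is known about singularities. Components may disappear under \eqref{MT}. Fusco, Julin and Morini \cite{FJM26} showed that Mullins--Sekerka flows of small area become singular if the initial set is not diffeomorphic to a ball; their argument does not describe the singularity. Pinch-off at the rate $(T-t)^{1/3}$ was found experimentally and numerically by Aagesen et al.\ \cite{Aag10}, and numerically by Morrow, Dallaston and McCue \cite{MDM19}. For surface diffusion, which is a local law, see Wheeler \cite{Whe26}. Agrawal and Patel \cite{AgPa25} and Wan and Yang \cite{WaYa26} constructed {\em forward} self-similar solutions of the one-phase problem, which round off a corner or a cone. Without surface tension, breakdown of smoothness is due to Castro, C\'ordoba, Fefferman and Gancedo \cite{CCFG13}. We are not aware of an earlier proof of asymptotically conical self-similar blow-up for \eqref{M} or \eqref{MT} in three dimensions.

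Several ideas come from other geometric problems. The picture resembles the degenerate neckpinches of mean curvature flow \cite{AnVe97}, although those are not self-similar. Joining spheres by catenoidal necks subject to a balancing condition is Kapouleas' method \cite{Kap90}. Closed flows with a prescribed conical singularity model were obtained by Stolarski \cite{Sto22} for Ricci flow and by Lee and Zhao \cite{LeZh24} for mean curvature flow; like them, we adjust finitely many unstable modes. Formula \eqref{duh} below is a backward analogue of a formula in \cite{WaYa26}.

\medskip
Throughout, $B_R$ is the ball of radius $R$ about the origin, $\Lambda=(-\Delta)^{1/2}$ on $\R^2$, and $k=21/2$. Given a weight $\rho$, the weighted H\"older space $C^j_\gamma$ has the norm
$$\|f\|_{j,\gamma}=\sup_x\rho(x)^{-\gamma}\,|f(x+\rho(x)\,\cdot\,)|_{C^j(B_{1/2})},$$
where only the part of the ball on which $f$ is defined is taken into account. In Sections 2--4 we use $\rho=(1+|x|^2)^{1/2}$. Finally, $\dot H^1$ denotes the functions in $L_6$ with gradient in $L_2$.

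\section{Linear model problems}
In this section we treat two linear problems which govern the conical end of $\Sigma$. The first is a transmission problem, for which we need estimates that are uniform in $\ep\in[0,1]$. Let $A=1$ on $\R^3_-=\{z<0\}$ and $A=\ep$ on $\R^3_+$. For any norm we write $\|U\|^\ep=\|U|_{\R^3_-}\|+\ep\|U|_{\R^3_+}\|$. If $\ep=0$, the upper half-space is discarded.

\begin{proposition}\label{flat}
Let $b$ be a symmetric matrix field such that $\|b\|_{k-1,0}$ is small on both half-spaces. Then the $\dot H^1$-solution of
$$-{\rm div}\,(A(I+b)\nabla U)=Ag+q\,\delta_{\{z=0\}}$$
satisfies $\|U\|^\ep_{k,-3/4}\lesssim\|q\|_{k-1,-7/4}+\|g\|^\ep_{k-2,-11/4}$. A solution in $B_1$ with $g=0$ satisfies $|U|^\ep_{C^k(B_{1/2})}\lesssim|U|^\ep_{L_1(B_1)}+|q|_{C^{k-1}(B_1)}$. The constants do not depend on $\ep$.
\end{proposition}
\begin{proof}
Let $b=0$ and $\tilde U(y,z)=U(y,-z)$. In $\R^3_-$ the function $U+\ep\tilde U$ solves a Neumann problem with datum $q$, and $\ep(U-\tilde U)$ solves a Dirichlet problem with datum $0$. The reflected Newtonian kernels give the decay $\rho^{-3/4}$, and Schauder estimates give the derivatives. Both $U$ and $\ep\tilde U$ are combinations of these two functions with bounded coefficients. Small $b$ is handled by a Neumann series; note that $C^k_{-3/4}\subset\dot H^1$. The local estimate follows by the usual cut-off and interpolation argument.
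\end{proof}

In the same way, $\Lambda:C^k_{-3/4}\to C^{k-1}_{-7/4}$ is an isomorphism, and its inverse is convolution with $1/(2\pi r)$. The second problem is the equation for self-similar solutions, linearized at the plane. For $0<\lambda\le1$ and radial $h$ on $\R^2$ we put
$$L=\lambda^{-1/3},\qquad \|h\|_\lambda=\|\nabla^2h\|_{k,-3/4}+\lambda\|h-y\cdot\nabla h\|_{k-1,-7/4}.$$

\begin{proposition}\label{drift}
The following holds with constants independent of $\lambda$.
\begin{enumerate}
\item[{\bf (i)}] If $\|h\|_\lambda\le1$, then $h-cr\in C^k_{-7/4}(\{r\ge L\})$ for some number $c$, and
$$\|\nabla h\|_{k-1,0}\lesssim L^{1/4},\quad \sup_{B_L}|h|\lesssim L^{5/4},\quad \lambda|h-y\cdot\nabla h|\lesssim(L+r)^{-7/4}.$$
\item[{\bf (ii)}] For radial $F\in C^k_{-3/4}$ the equation
$$-\Delta h-\lambda\Lambda^{-1}(h-y\cdot\nabla h)=F$$
has a radial solution $h=\cS_\lambda F$, linear in $F$, with $\|h\|_\lambda\lesssim\|F\|_{k,-3/4}$.
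\item[{\bf (iii)}] If $|F-Q/(2\pi r)|\le A_1r^{-3/2}+A_2r^{-3/4}$, then the slope $c$ of $\cS_\lambda F$ satisfies $|c+Q/2\pi|\lesssim A_1L^{-1/2}+A_2L^{1/4}$.
\end{enumerate}
\end{proposition}
\begin{proof}
{\bf (a)} Let $e=h-rh'$. Then $h=cr+r\int_r^\infty e(s)s^{-2}ds$, and on $r\ge L$ the second term has $C^k_{-7/4}$-norm $\lesssim L^3$. On $r\le L$, integration of $h''$ from the origin gives $|h'|\lesssim L^{1/4}$. Comparing at $r=L$ we get $|c|\lesssim L^{1/4}$. Since $|e(L)|\lesssim L^{5/4}$ and $e'=-rh''$, we have $|e|\lesssim L^{5/4}$ on $r\le L$. This proves (i).

\step{b} The semigroup $P_t=e^{-t\Lambda^3}$ has the kernel $t^{-2/3}K(t^{-1/3}y)$, where $|\nabla^jK|\lesssim\rho^{-5-j}$. Let $g=\Lambda F$, normalized by $\|g\|_{k-1,-7/4}=1$. Then
\begin{equation}\label{kernel}
|\nabla^jP_tg(y)|\lesssim d^{-7/4-j}\,(d/t^{1/3})^{(j-k+1)_+},\qquad d=\rho(y)+t^{1/3}.
\end{equation}
For $t^{1/3}\ge\rho(y)$ this follows from the kernel bound. Otherwise we separate the part of $g$ supported within distance $\rho(y)/2$ of $y$, and use its smoothness. By interpolation \eqref{kernel} extends to non-integer $j$, with the local H\"older seminorm on the left.

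Put $\tau(t)=(1-e^{-3\lambda t})/(3\lambda)$. The function $v(t,y)=e^{\lambda t}(P_{\tau(t)}g)(e^{-\lambda t}y)$ solves $\partial_tv=-\Lambda^3v+\lambda(v-y\cdot\nabla v)$ with $v(0)=g$. We define
\begin{equation}\label{duh}
h(y)=h_0+\int_0^\infty\big(v(t,y)-v(t,0)\big)\,dt;
\end{equation}
the integral converges because $g$ is radial. We claim that $|\nabla^jh|\lesssim\rho^{5/4-j}$ for $2\le j\le k+2$.

For $t\le1/\lambda$ we have $\tau\asymp t$. If $j<k+2$, the integral of \eqref{kernel} over $t>0$ is $\lesssim\rho^{5/4-j}$. For the top seminorm at two points $y,y'$ we split the integral at $t=|y-y'|^3$ and use \eqref{kernel} with $j=k+3/2$ and $j=k+5/2$. For $t\ge1/\lambda$ we have $\tau\asymp L^3$, and with $s=e^{-\lambda t}$ the contribution is at most a constant times
$$\int_0^1s^{j-2}(s\rho+L)^{5/4-j}\,ds\le\rho^{5/4-j}\int_0^1s^{-3/4}\,ds .$$
This proves the claim.

By the equation for $v$, the radial function $\Lambda^3h-\lambda(h-y\cdot\nabla h)-g$ has vanishing Hessian. So it is constant, and we choose $h_0$ to make it zero. Then $\lambda(h-y\cdot\nabla h)=\Lambda(-\Delta h-F)$, and (ii) follows.

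\step{c} By \eqref{duh} and dominated convergence,
$$c=\lim_{r\to\infty}h'(r)=L^3\int_0^\infty(\Lambda P_{L^3/3}F)'(s)\,\frac{ds}s .$$
If $|F|\le r^{-\gamma}$ with $0<\gamma<2$ and $L=1$, the derivative under the integral is $\lesssim\min(s,s^{-\gamma})$. By scaling, such an $F$ contributes $O(L^{1-\gamma})$. For $F=1/(2\pi r)$ the Hankel transform and $\int_0^\infty J_1(s)\,ds/s=1$ give the value
$-\frac{L^3}{2\pi}\int_0^\infty\xi^2e^{-L^3\xi^3/3}d\xi=-\frac1{2\pi}$.
\end{proof}

\section{Necks, traces, and potentials}
In this section we introduce a compact family of candidate surfaces and estimate their potentials. Let $\Sigma$ separate the first phase $E$ from the second phase $D$, and put
$$q=\lambda\,x\cdot\nu,\qquad \cE(\varphi,\psi)=\int_E\nabla\varphi\cdot\nabla\psi+\ep\int_D\nabla\varphi\cdot\nabla\psi,\qquad\cE(\varphi)=\cE(\varphi,\varphi).$$
We set $\eta=0$ for \eqref{MT} and $\ep=0$ for \eqref{M}. The form $\cE$ is considered on $\dot H^1(\R^3)$ in the first case and on $\dot H^1(E)$ in the second. The family $(-3\lambda t)^{1/3}\Sigma$ is a solution if
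\begin{equation}\label{shr}
H=u+\eta w\ \text{ on }\Sigma,\qquad \cE(u,\varphi)=\int_\Sigma q\varphi,\qquad\int_D\nabla w\cdot\nabla\varphi=\int_\Sigma q\varphi
\end{equation}
for all $\varphi$. The function $w\in\dot H^1(D)$ is needed only for \eqref{M}, where $u_1=u$ and $u_2=-\eta w$. We put $\kappa=\eta+1/(1+\ep)$.

Besides $\lambda\in[\lambda_-\delta,\lambda_+\delta]$ there is one free parameter $p$:
\begin{itemize}
\item for \eqref{MT}, $\delta=\ep\log(1/\ep)$, and $p=a\in[a_-\delta,a_+\delta]$ is the neck radius;
\item for \eqref{M}, the neck radius is $a=\delta$, and $p=\eta\in[\eta_-,\eta_+]$.
\end{itemize}
The positive numbers $\lambda_\pm,a_\pm,\eta_\pm$ are absolute constants, specified in Section 4. After them we choose $M\ge1$, then $M'$, and finally $\delta$ small. In Sections 3 and 4, constants in $\lesssim$ do not depend on $M,M'$, whereas $O(\cdot)$ and $o(\cdot)$ may.

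\medskip
Let $S$ be the part of the unit sphere above the parallel of radius $1/4$ in the lower hemisphere. Let $J=[-1/4,8]$, with the measure $|s|\,ds$. Put $f_0=2$ on $S$ and on $[-1/4,0)$, and $f_0=0$ on $[0,8]$. We let $\cK$ be the set of all $(f,h,\lambda,p)$, with $f$ a function on $S\sqcup J$ which is axisymmetric on $S$ and with $h$ radial on $\R^2$, such that
\begin{equation}\label{class}
\begin{gathered}
|f|\le4,\qquad |f-f_0|_{L_4}\le M\delta^{1/2},\qquad\int_0^8|f|\,s\,ds\le M\delta,\\
|f^{(j)}(s)|\le M\delta(s-1)^{-1-j}\quad(1<s\le8,\ 0\le j\le10),
\end{gathered}
\end{equation}
and $\|h\|_\delta\le M'\delta$. Let $q_0=\lambda(h-y\cdot\nabla h)$, and let $H[h]=-{\rm div}\,(\nabla h/\sqrt{1+|\nabla h|^2})$. Proposition~\ref{drift}(i) gives
\begin{equation}\label{hsmall}
\begin{gathered}
\|\nabla h\|_{k-1,0}=O(\delta^{11/12}),\quad |h|_{C^k(B_9)}=O(\delta^{7/12}),\quad\|H[h]+\Delta h\|_{k,-3/4}=O(\delta^2),\\
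|q_0|_{L_{4/3}}+|q_0|_{L_\infty}+|\Lambda^{-1}q_0|_{C^k(B_8)}=o(\delta).
\end{gathered}
\end{equation}
For the third bound, note that $H[h]+\Delta h=G(\nabla h):\nabla^2h$ with $G$ vanishing to second order at $0$. By the tame product estimate, only one factor has to be measured in the top norm, and the other two are controlled by the first bound.

To each element of $\cK$ we attach a surface of revolution $\Sigma$. Recall that if $\nu=(\sin\theta,\cos\theta)$ in the $(r,z)$-plane, then
\begin{equation}\label{first}
d(r\sin\theta)=Hr\,dr
\end{equation}
along the profile curve. The surface has three pieces.

\smallskip\noindent{\em The neck.} For $s\in J$ we put
\begin{equation}\label{neck}
r(s)=\sqrt{a^2+s^2},\qquad m(s)=a+\int_0^sf(t)\,t\,dt,\qquad z'(s)=-\frac{m\,|s|}{r\sqrt{r^2-m^2}} .
\end{equation}
Since $|m-a|\le2s^2$, we have $s^2/2\le r^2-m^2\le3s^2/2$ for $|s|\le1/4$. For $s\ge0$ we have $m=O(\delta)$. So \eqref{neck} defines a $C^{1,1}$-curve with $r\sin\theta=m$, and hence with $H=f$.

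\smallskip\noindent{\em The cap $\Sigma^0$.} At $s=-1/4$ we attach, with matching tangent plane, a vertical translate of $\{(1+\phi(\xi))\xi:\xi\in S\}$ having mean curvature $f+\omega$, where $\omega$ is an unknown constant. The matching prescribes $\phi$ and its conormal derivative on $\partial S$, and both are $O(\delta^{1/2})$. On axisymmetric functions in $W^2_4(S)$, the linearization $(\phi,\omega)\mapsto-(\Delta_S+2)\phi-\omega$ with these two boundary conditions has index zero. An element of its kernel has the form $\phi=-\omega/2+C\xi_3$, and the boundary conditions force $C=\omega=0$. So the inverse function theorem yields a unique small solution, and $|\phi|_{W^2_4}+|\omega|=O(\delta^{1/2})$.

\smallskip\noindent{\em The end.} For $r\ge7$ we use the graph of $h$ instead of \eqref{neck}. On $6\le r\le7$ we interpolate between the two slopes with a fixed cut-off. This also fixes the vertical position of the other pieces.

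\smallskip
Let $E$ be the side of $\Sigma$ which lies below the end, and $z_0=z(0)$. The disk $W=\{r\le a,\ z=z_0\}$ divides $E$ into the bud $E^+$ and the bulk $E^-$, and it divides $\Sigma$ into $\Sigma^\pm$. We write $\Sigma_\varrho$ for the part of the neck with $|s|\le\varrho$, and $\bar\varphi$ for the mean of $\varphi$ over $\Sigma^0$. The width of the gap is $g(r)=z(-s)-z(s)$, where $r=r(s)$ and $0<s\le1/4$.

By H\"older's inequality,
\begin{equation}\label{mest}
m=a+f_0s^2/2+O(\delta^{1/2}|s|^{3/2})=a+f_0s^2/2+o(a+s^2).
\end{equation}
Hence $g\asymp\int_0^s(a+t^2)(a^2+t^2)^{-1/2}dt$, so $\Sigma$ is embedded and
\begin{equation}\label{gap}
g(r)\asymp a\log(r/a)+r^2,\qquad 2a\le r\le1/4,
\end{equation}
with absolute constants. In this range both sides of the gap are graphs of bounded slope. By \eqref{hsmall} and \eqref{mest}, $\Sigma$ has the asymptotic shape described in Theorem~\ref{thm1}(c), uniformly on $\cK$, and the convergence is in $C^1$ away from the origin. On $\Sigma^-\cap\{r\le7\}$ we have $|z|+|x\cdot\nu|=O(\delta^{1/2})$, and for $r\ge7$ we have $q\,d\Sigma=q_0\,dy$. Since $x\cdot\nu=z$ on the limiting sphere, it follows that
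\begin{equation}\label{q}
\begin{gathered}
|q|\lesssim\delta,\qquad|q|_{L_{4/3}(\Sigma^-)}=o(\delta),\\
\int_{\Sigma^+}q=4\pi\lambda+o(\delta),\qquad\int_{\Sigma^+}(z-z_0)\,q=\frac{16\pi}3\lambda+o(\delta).
\end{gathered}
\end{equation}

\begin{proposition}\label{trace}
\hfill
\begin{enumerate}
\item[{\bf (i)}] With absolute constants,
$$|\varphi-\bar\varphi|_{L_4(\partial E^+)}+|\varphi|_{L_4(\partial E^-)}+|\varphi|_{L_6(E^-)}\lesssim|\nabla\varphi|_{L_2(E)},\qquad\varphi\in\dot H^1(E).$$
\item[{\bf (ii)}] If $\varphi\in\dot H^1(D)$ is axisymmetric, $|\nabla\varphi|_{L_2(D)}=1$, and $\delta^{1/2}\le\varrho\le1/4$, then
$$|\varphi|_{L_4(\Sigma\setminus\Sigma_{1/8})}\lesssim1,\qquad|\varphi|_{L_4(\Sigma)}\lesssim\delta^{-1/3},\qquad|\varphi|_{L_1(\Sigma_\varrho)}\lesssim\varrho .$$
\end{enumerate}
\end{proposition}
\begin{proof}
{\bf (a)} Outside an $O(a)$-neighborhood of $W$, the boundaries of $E^\pm$ are uniformly Lipschitz graphs over a sphere and a plane, respectively. Inside it, after magnification by $1/a$, they converge piecewise in $C^1$ to a half catenoid closed up by its waist disk. Thus $E^+$ and $E^-$ are uniformly bi-Lipschitz images of a ball and a half-space, and (i) follows from the usual trace and Sobolev inequalities.

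\step{b} Removing from $D$ the part of the gap with $r<1/16$ leaves a uniformly Lipschitz domain, on which the trace and Sobolev inequalities hold. This gives the first bound. Let $\hat\varphi(r)$ be the vertical mean of $\varphi$ over the gap. As the slopes are bounded, $|\hat\varphi'|\lesssim g^{-1}\int|\nabla\varphi|\,dz$. Since $g\gtrsim r^2+a^{1/2}r$, we get
$$|\hat\varphi(r)|\lesssim1+\Big(\int_r^{1/4}\frac{dt}{t\,g(t)}\Big)^{1/2}\lesssim\min(r^{-1},a^{-1/4}r^{-1/2}).$$
So the $L_4$-norm of $\hat\varphi$ is $\lesssim(a^{-1}\log(1/a))^{1/4}$, and its $L_1$-norm on $\Sigma_\varrho$ is $\lesssim\varrho$.

Now cut the gap in the $(r,z)$-plane into cells $Z$ of diameter comparable to $g$. The planar trace inequality yields
$$\int_{\partial Z\cap\Sigma}|\varphi-\hat\varphi|^4\,r\,dr\lesssim\frac gr\Big(\int_Z|\nabla\varphi|^2\,r\,dr\,dz\Big)^2 .$$
The part $r\le2a$ is joined to the first cell, with $\hat\varphi=\hat\varphi(2a)$ there. Since $g\lesssim r$, summation gives $|\varphi-\hat\varphi|_{L_4}\lesssim1$, and (ii) follows.
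\end{proof}

The {\em conductance} between bud and bulk is $\cC=\min\{\cE(\varphi):\bar\varphi=1\}$. Its minimizer $\varphi_*$ satisfies $\cE(\varphi_*,\varphi)=\cC\bar\varphi$ for all $\varphi$. The value $9/4$ in the next result matters, because $9/4<3\pi/4$.

\begin{proposition}\label{cond}
There are absolute constants $c_0,C_0>0$ such that
$$c_0\max\{a,\ \ep\log(1/\delta)\}\le\cC\le\tfrac94\,a+C_0\,\ep\log(1/\delta).$$
\end{proposition}
\begin{proof}
The Dirichlet integral of the capacitary potential of the unit disk in $\R^3$ equals $8$. By scaling a fixed approximation of it, we find a smooth function $\psi_a$ which equals $1$ near $W$, is supported within distance $O(a)$ of $W$, and has $\int|\nabla\psi_a|^2\le9a$. Let $\chi_0=1$ on $E^+$ and $\chi_0=0$ on $E^-$. We extend $\chi_0$ to the gap as an affine function of $z$, and to the rest of $D$ with bounded support and bounded gradient. Then $\varphi=\psi_a/2+(1-\psi_a)\chi_0$ is admissible, and $|\nabla\varphi|=|\nabla\psi_a|/2$ in $E$. By \eqref{gap} its Dirichlet integral over $D$ is $\lesssim1+\int_{2a}^{1/4}r\,dr/g\lesssim\log(1/\delta)$. This is the upper bound.

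Proposition~\ref{trace}(i), applied on $W$ from both sides, gives $|W|^{1/4}\lesssim\cC^{1/2}$, that is, $a\lesssim\cC$. It also shows that the values of $\varphi_*$ on the two sides of the gap differ by $1+e$, where $|e|_{L_4}=O(\delta^{1/2})$. Integrating along vertical segments we obtain
$$\cC\gtrsim\ep\int_{\delta^{1/4}<r<1/4}\frac{(1+e)^2}{r^2}\,dy\gtrsim\ep\log(1/\delta),$$
because the integral of $e^2/r^2$ over this annulus is $O(\delta^{3/4})$.
\end{proof}

We define $w$ by \eqref{shr}. In order to keep the size of the bud fixed, we define $u$ together with a multiplier $\beta\in\R$ by
\begin{equation}\label{udef}
\bar u=2,\qquad\cE(u,\varphi)=\int_\Sigma q\varphi+\beta\bar\varphi\quad\text{for all }\varphi .
\end{equation}
Let $U$ be the trace of $u+\eta w$ on $\Sigma$. On the sheet $r\ge5$ we view $U$ as a function of $y$. Let $f^+$ be the function on $S\sqcup J$ given by the values of $U$ at the corresponding points; for $s>0$ this is the point of $\Sigma^-$ with radius $r(s)$.

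\begin{proposition}\label{pot}
\hfill
\begin{enumerate}
\item[{\bf (i)}] $\beta=2\cC-4\pi\lambda+o(\delta)$, \ $\cE(u)\lesssim\delta$, \ $|u|\le3$, and $|\nabla w|_{L_2(D)}\lesssim\delta$.
\item[{\bf (ii)}] If $M$ is large enough, then $f^+$ satisfies \eqref{class}.
\item[{\bf (iii)}] On $r\ge5$ we have $U=\kappa\Lambda^{-1}q_0+R$ with $\|R\|_{k,-3/4}\lesssim\delta$. If $\beta=0$, then
$$R=\frac{\kappa Q}{2\pi r}+O(\delta r^{-2})+O(\delta^{3/2}r^{-3/4}),\qquad Q=4\pi\lambda+o(\delta).$$
\end{enumerate}
\end{proposition}
\begin{proof}
{\bf (a)} Write $u=2\varphi_*+u_0$. Then $\bar u_0=0$ and $\cE(u_0)=\int_\Sigma qu_0$. By \eqref{q} and Proposition~\ref{trace}(i) we get $\cE(u_0)\lesssim\delta^2$, hence $\cE(u)\lesssim\delta$ and
$$|u-2|_{L_4(\Sigma^+)}+|u|_{L_4(\Sigma^-)}\lesssim\delta^{1/2}.$$
Testing \eqref{udef} with $\varphi_*$ gives $\beta=2\cC-\int_\Sigma q\varphi_*=2\cC-4\pi\lambda+o(\delta)$. Testing the equation for $w$ with $w$ and using Proposition~\ref{trace}(ii) gives $|\nabla w|_{L_2}\lesssim\delta$, and then $|w|_{L_4(\Sigma)}\lesssim\delta^{2/3}$.

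\step{b} We use Stampacchia's lemma \cite[Chapter II, Lemma B.1]{KiSt80}: if $\mu\ge0$ is nonincreasing and $(l'-l)^4\mu(l')\le K^4\mu(l)^3$ for $l'>l\ge l_0$, then $\mu$ vanishes at $l_0+3K\mu(l_0)^{1/2}$.

Let $\mu(l)$ be the area of $\Sigma\cap\{|u|>l\}$. By (a), $\mu(5/2)\lesssim\delta^2$. For $l\ge5/2$ the function $\varphi=(|u|-l)_+\,{\rm sign}\,u$ therefore vanishes on half of $\Sigma^0$, so that $\bar\varphi$ is controlled by $\nabla\varphi$. Hence
$$|\varphi|^2_{L_4(\Sigma)}\lesssim\cE(\varphi)=\cE(u,\varphi)\lesssim\delta\,|\varphi|_{L_4(\Sigma)}\,\mu(l)^{3/4}.$$
The lemma applies with $K\lesssim\delta$. For $l=3$ we obtain $\cE(\varphi)=0$, so $|u|\le3$ everywhere. For $w$ the same argument works with $K\lesssim\delta^{1/3}$ and $l_0=\delta^{1/3}$, and it yields $|w|\lesssim\delta^{1/3}$. This proves (i) and the first two conditions in \eqref{class}.

\step{c} Write $u=u'+u''$, where $u''$ is generated by the source $q$ on $\Sigma^-$. Then $\cE(u'')\lesssim\delta^2$. The source of $u'$ has $L_1$-norm $\lesssim\delta$, so the truncation of $u'$ at height $l$ has energy $\lesssim l\delta$. By Proposition~\ref{trace}(i), the set $\{|u'|>l\}$ has area $\lesssim(\delta/l)^2$ in $\Sigma^-$ and volume $\lesssim(\delta/l)^3$ in $E^-$. Consequently $|u|_{L_1(\Sigma^-\cap B_9)}\lesssim\delta$. Moreover, the mean of $|u|$ over the part of $E^-$ within distance $d\le1$ of a point of $\Sigma^-$ is $\lesssim\delta/d$. By (a), $w$ obeys the same $L_1$-bound, and away from the gap the same bound for means over $D$. This gives the third condition in \eqref{class}.

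At a point with $1<s\le8$, let $d$ be a small multiple of $s-1$. After magnification by $1/d$ the surface is a graph whose slope is $o(1)$ in $C^{k-1}$. The local estimate of Proposition~\ref{flat} applies to $u$, where $\ep|u|\le3\ep\lesssim\delta$ in $D$. Its mirror image with $\ep=0$ applies to $w$. This yields the last condition in \eqref{class}. None of the constants depends on $M$, and (ii) follows.

\step{d} Let $\hat h$ be the height of $\Sigma^-$, cut off so that it vanishes for $r\le2$ and is unchanged for $r\ge5/2$. Then $\|\hat h\|_{k,1}=O(\delta^{1/2})$. We flatten $\Sigma\setminus B_3$ by the map $(y,z)\mapsto(y,z+\hat h(y)\chi_1(z/\rho(y)))$, where $\chi_1$ is a fixed bump function with $\chi_1(0)=1$. Then we multiply $u$ by a cut-off $\chi$ which vanishes near $\bar B_3$ and equals $1$ outside $B_4$. The product solves the problem of Proposition~\ref{flat} with $\|b\|_{k-1,0}=O(\delta^{1/2})$.

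Its source is $q_0\delta_{\{z=0\}}$ plus terms supported in $B_8$. These have norm $\lesssim\delta$, by (c), \eqref{hsmall} and the local estimate. Testing \eqref{udef} with $1-\chi$ shows that their total mass is $Q=4\pi\lambda+\beta+o(\delta)$. Replacing $b$ by $0$ changes the solution by $O(\delta^{3/2})$ in norm. For $b=0$, the source $q_0$ produces the trace $(1+\ep)^{-1}\Lambda^{-1}q_0$. The other terms produce a trace of norm $\lesssim\delta$ which equals $(1+\ep)^{-1}Q/(2\pi r)+O(\delta r^{-2})$. The same reasoning applies to $w$, and (iii) follows.
\end{proof}

\section{Volume, force, and self-similar solutions}
In this section we solve \eqref{shr}. It remains to remove the multipliers $\beta$ and $\omega$, which correspond to the two relations in \eqref{balance}. We start with the force which the outer fluid exerts on the bud.

\begin{proposition}\label{force}
Uniformly on $\cK$,
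$$\int_{\Sigma^+}w\,\nu_3=B\lambda+o(\delta),\qquad B=2\pi\Big(\sum_{n\ge1}(n^{-2}+n^{-3})-\frac83\Big)>0.$$
\end{proposition}
\begin{proof}
Let $S_0$ be the unit sphere about $e_3$, and let $d_b(x)=(z-b)/|x-be_3|^3$. We use the classical method of images, see \cite[Chapter V]{Lam32}: if $be_3$ has distance $l>1$ from $e_3$ and $b'e_3$ is its inverse point with respect to $S_0$, then $d_b-l^{-3}d_{b'}$ has zero normal derivative on $S_0$. The function
$$\Psi_N=\sum_{n=1}^N\frac1{2n^3}\,(d_{1/n}-d_{-1/n})$$
is even in $z$. On $S_0$ it satisfies $-\partial_\nu\Psi_N=\nu_3+e_N$ with $e_N=\partial_\nu d_{-1/N}/(2N^3)$. The errors $e_N$ are uniformly bounded, and they tend to zero uniformly away from the origin.

Fix $N$. For small $\delta$ all poles lie in $E$, and hence $\int_\Sigma q\Psi_N=-\int_\Sigma w\,\partial_\nu\Psi_N$. By Propositions~\ref{trace}(ii) and \ref{pot}(i), $w/\delta$ is bounded in $L_4$ away from the origin, and its $L_1$-norm on $\Sigma_\varrho$ is $\lesssim\varrho$. On $\Sigma^-\setminus\Sigma_\varrho$ we have $\partial_\nu\Psi_N\to0$ in $L_{4/3}$. We let first $\delta\to0$, then $\varrho\to0$, and finally $N\to\infty$. This gives the assertion with $B=\lim_N\int_{S_0}(1+\nu_3)\Psi_N$.

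A dipole $d_b$ inside $S_0$ contributes $4\pi/3$ to this integral. A dipole outside contributes $4\pi d_b(e_3)+\frac{4\pi}3\partial_zd_b(e_3)$. Therefore
$$B=2\pi\sum_{n\ge1}\Big(\frac1{3n^3}-\frac1{n(n+1)^2}+\frac2{3(n+1)^3}\Big),$$
which is the stated value. It is positive because $\pi^2/6+1+1/8>8/3$.
\end{proof}

\noindent
We can now give the {\bf proof of Theorem \ref{thm1}}.

\step{a} {\em Choice of the intervals.} With $c_0,C_0$ from Proposition~\ref{cond}, we choose $a_-<a_+$ and $\eta_-<\eta_+$ such that
\begin{equation}\label{ends}
2\pi a_-<c_0,\quad(2\pi-6)a_+>3C_0,\quad\frac{9B}{8\pi}\,\eta_-<2\pi-6,\quad c_0B\eta_+>4\pi^2 .
\end{equation}
Then $\cC\asymp\delta$ on $\cK$. By Proposition~\ref{pot}(i) we can choose $\lambda_\pm$ such that $\beta>0$ for $\lambda=\lambda_-\delta$ and $\beta<0$ for $\lambda=\lambda_+\delta$.

\step{b} {\em The fixed point.} Let $\zeta$ be a radial cut-off with $\zeta=0$ for $r\le5$ and $\zeta=1$ for $r\ge6$. Let $\psi\in C_c^\infty(B_1)$ be radial with $\int\psi\,r\,dr=1$. Given an element of $\cK$, we choose $b_0\in\R$ such that $\int_0^6(\zeta U+b_0\psi)\,r\,dr$ equals the value of $m$ at $r=6$, and we put
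$$F=\zeta U+b_0\psi-\kappa\Lambda^{-1}q_0-(H[h]+\Delta h),\qquad h^+=\cS_{\kappa\lambda}F .$$
By Proposition~\ref{pot}(iii) and \eqref{hsmall} we have $|b_0|+\|F\|_{k,-3/4}\lesssim M\delta$. So $\|h^+\|_\delta\le M'\delta$ if $M'$ is a large multiple of $M$. Let $\lambda^+$ be the point of $[\lambda_-\delta,\lambda_+\delta]$ nearest to $\lambda+\beta$. Let $p^+$ be the admissible value nearest to $a-\omega$ for \eqref{MT}, and nearest to $\eta+\omega$ for \eqref{M}. Then $(f,h,\lambda,p)\mapsto(f^+,h^+,\lambda^+,p^+)$ maps $\cK$ into itself.

We use the weak$^*$ topology of $L_\infty$ for $f$ and the topology of $C^2_{loc}$ for $h$. Then $\cK$ is convex, compact and metrizable. Keep $\delta$ fixed and take a convergent sequence in $\cK$. By \eqref{neck}, the uniqueness of the cap, and the uniform $W^2_4$-bounds, the surfaces converge in $C^1_{loc}$ and the numbers $\omega$ converge. The sources $q$ have uniformly small tails in $L_{4/3}$. So $\beta$, $u$ and $w$ converge, by uniqueness for the limit problem, and the traces converge locally in $L_2$. Finally $h^+$ converges, by dominated convergence in \eqref{duh}. Hence the map is continuous, and the Schauder--Tychonoff theorem gives a fixed point.

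At the fixed point $f=f^+$ and $H[h]=\zeta U+b_0\psi$. By \eqref{first} and the choice of $b_0$, the quantity $r\sin\theta$ is the same for the graph of $h$ and for the curve \eqref{neck} at $r=6$. For both it has the derivative $rU$ on $6\le r\le7$. So the two slopes which were interpolated coincide, and
$$H=u+\eta w+\omega\,1_{\Sigma^0}\quad\text{on }\Sigma .$$
By (a), $\lambda^+=\lambda$ is impossible at an endpoint. Therefore $\beta=0$ and $\lambda=\cC/2\pi+o(\delta)$.

\step{c} {\em The force balance.} Let $\varphi=z-z_0$ on $E^+$ and $\varphi=0$ on $E^-$. Put $s^2=(r^2-a^2)_+$. By \eqref{neck} and \eqref{mest} there is $c_1>0$ such that $z-z_0\ge2c_1s^2$ on $E^+$ and $z-z_0\le c_1s^2$ on $E^-\cap B_9$. Comparison with the Lipschitz function $z-z_0-c_1s^2$ shows that $\varphi\lesssim{\rm dist}(\cdot,E^-)$ on $E^+$. So $\varphi$ is Lipschitz on $E$ for the Euclidean distance, and it has an extension supported in $B_4$ with $|\nabla\varphi|\lesssim1$.

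We test \eqref{udef} with $\varphi$. The integral over $D$ is $\lesssim(\ep\,\cE(u))^{1/2}=o(\delta)$. The integral over $E$ equals
$$\int_{E^+}\partial_zu=\int_{\Sigma^+}u\,\nu_3-\int_Wu=\int_{\Sigma^+}u\,\nu_3+O(\delta^2).$$
By \eqref{q} this yields $\int_{\Sigma^+}u\,\nu_3=16\pi\lambda/3+o(\delta)$. On the other hand, \eqref{first} gives $\int_{\Sigma^+}H\nu_3=2\pi a$. With Proposition~\ref{force} and $r_1=r(-1/4)$ we arrive at
\begin{equation}\label{omega}
\pi r_1^2\,\omega=2\pi a-\Big(\frac83+\frac{\eta B}{2\pi}\Big)\cC+o(\delta).
\end{equation}

For \eqref{MT} we have $\ep\log(1/\delta)=(1+o(1))\delta$. Proposition~\ref{cond} and \eqref{ends} then show that $\omega<0$ if $a=a_-\delta$, and $\omega>0$ if $a=a_+\delta$. For \eqref{M} they show that $\omega>0$ if $\eta=\eta_-$, and $\omega<0$ if $\eta=\eta_+$. In all four cases $p^+\ne p$. So $p$ is an interior point and $\omega=0$. Thus \eqref{shr} holds, and elliptic bootstrapping shows that $\Sigma$ is smooth.

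\step{d} {\em The end.} By Proposition~\ref{drift}(i), $h-cr\in C^k_{-7/4}$ for large $r$. Proposition~\ref{pot}(iii) gives $F=\kappa Q/(2\pi r)+O(\delta r^{-3/2})+O(\delta^{3/2}r^{-3/4})$. Hence $c=-2\kappa\lambda+o(\delta)$ by Proposition~\ref{drift}(iii). The potentials are $O(|x|^{-3/4})$ by the proof of Proposition~\ref{pot}, and the sharper decay is obtained in \eqref{ustar} below. \hfill$\square$

\section{Linearization}
In this section we study the linearized flow. From now on $\Sigma$ is fixed, and constants may depend on it. We put
$$\Sigma_*=(3\lambda)^{1/3}\Sigma,\qquad\Gamma_*(t)=|t|^{1/3}\Sigma_*,\qquad\rho=(|x|^2+|t|^{2/3})^{1/2},\qquad t<0 .$$
After a translation and a dilation we may assume that $B_4\subset\Omega$. Choose an embedded sphere $\Gamma_\infty\subset\Omega$ which agrees with the cone $\{z=cr\}$ in $B_3$, has its interior below the cone, and is smooth away from the vertex. For small $|t|$, let $\Gamma_b(t)$ agree with $\Gamma_*(t)$ in $B_1$ and with $\Gamma_\infty$ outside $B_2$. In between we interpolate the height functions with a fixed cut-off.

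By a {\em reference family} we mean $\Gamma_*(t)$ in $\R^3$ or $\Gamma_b(t)$ in $\Omega$. Near each of its points, and in a ball whose radius is a fixed small multiple of $\rho$, a reference surface is a single graph with uniform $C^k$-bounds after scaling. For \eqref{M} in $\Omega$ we replace the outer boundary condition by $\partial_\nu u_2+\int_{\partial\Omega}u_2=0$. Since the total flux vanishes, this only fixes the free constant in the pressure.

\begin{proposition}\label{ell}
Let $-1<\gamma<0$ and $0<\alpha<1$. Consider the elliptic problem in \eqref{M} or \eqref{MT} on a reference surface, with a bulk source in $C^\alpha_{\gamma-2}$, Dirichlet or jump data in $C^{2+\alpha}_\gamma$ and, for \eqref{M}, flux data in $C^{1+\alpha}_{\gamma-1}$. It has a unique solution of class $C^{2+\alpha}_\gamma$ in both phases, with a bound which is uniform in $t$.
\end{proposition}
\begin{proof}
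Local extensions and a partition of unity at scale $\rho$ remove the interface data. By Schauder estimates it then suffices to bound the solution by $C\rho^\gamma$.

For \eqref{MT} we use the barrier $\rho^\gamma$, which satisfies $-\Delta\rho^\gamma\ge|\gamma|(1+\gamma)\rho^{\gamma-2}$. To deal with $\partial\Omega$, we add a multiple of the harmonic function outside a fixed ball in the first phase which vanishes on that ball and has normal derivative $1$ on $\partial\Omega$.

For \eqref{M} we have a uniformly elliptic equation in divergence form with bounded measurable coefficients. Its Green function in $\R^3$ is $\lesssim|x-x'|^{-1}$ by \cite{LSW63}, and $|x|^{-1}*\rho^{\gamma-2}\lesssim\rho^\gamma$. The correction needed on $\partial\Omega$ solves a coercive problem with bounded boundary data, and it is bounded by De Giorgi's estimate. In both cases, uniqueness in $\R^3$ holds among all solutions tending to zero at infinity, by the maximum principle.
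\end{proof}

The potentials $u_*$ and the velocity $V_*$ of $\Gamma_*(t)$ satisfy
\begin{equation}\label{ustar}
\|u_*\|_{k-2,-1}+\|V_*\|_{k-3,-2}\lesssim1 .
\end{equation}
By scaling we may take $t=-1$, and by Schauder estimates it suffices to show $|u_*|\lesssim1/\rho$. For \eqref{MT} this holds because $|H|\lesssim1/\rho$ and $1/\rho$ is superharmonic. For \eqref{M} we note that $H=-c/|x|+O(|x|^{-15/4})$ and $\partial_\nu|x|^{-1}=O(|x|^{-19/4})$, with corresponding bounds for derivatives. We subtract from $u_1$ the function $-c/|x|$, cut off near the origin, and remove the interface data. What remains has a source of size $O(\rho^{-4})$, so the Green function bound applies.

Let $u_b$ denote the potentials of $\Gamma_b(t)$, and let $\chi\in C_c^\infty(B_1)$ equal $1$ on $B_{1/2}$. Then $u_b-\chi u_*$ solves a problem with uniformly bounded data which vanish in $B_{1/2}$. So Proposition~\ref{ell} gives
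\begin{equation}\label{ub}
\|u_b-\chi u_*\|_{2+\alpha,-1/4}\lesssim1 .
\end{equation}

We look for solutions of the form $\{x+v(t,x)\nu:x\in\Gamma_b(t)\}$, and let $\partial_t$ denote the derivative along normal trajectories of the reference family. Let $V_b$ be the normal velocity of $\Gamma_b(t)$. Let $\nu_v$ be the normal of the perturbed surface, and $V[v]$ the velocity which \eqref{M} or \eqref{MT} assigns to it. The flow then reads
\begin{equation}\label{nonlin}
\partial_tv=\frac{V[v]+v\,\nabla_\Gamma V_b\cdot\nu_v}{\nu\cdot\nu_v}-V_b=:f_b(t)-\cA(t)v+N(t,v),
\end{equation}
where the three terms are the constant part, the linear part, and the remainder.

Let $1<\gamma<2$. The right-hand side is an analytic map from a ball in $C^{4+\alpha}_\gamma$ to $C^{1+\alpha}_{\gamma-3}$, with radius and bounds independent of $t$. To see this, we pull back the elliptic problem by the Hanzawa transform at scale $\rho$. The change in the coefficients is analytic in $v$, and it is small in the scale-invariant norms because $\rho^{\gamma-1}$ is bounded on $\Omega$. Since $\|u_b\|_{2+\alpha,-1}\lesssim1$, the change in the potentials solves a small perturbation of the problem of Proposition~\ref{ell} with weight $\gamma-2$, and a Neumann series applies. In particular,
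\begin{equation}\label{quad}
\|N(t,v)-N(t,\tilde v)\|_{1+\alpha,\gamma-3}\lesssim(\|v\|_{4+\alpha,\gamma}+\|\tilde v\|_{4+\alpha,\gamma})\,\|v-\tilde v\|_{4+\alpha,\gamma}.
\end{equation}
By \eqref{ub}, $\|f_b\|_{1+\alpha,-5/4}\lesssim1$. By local regularity, $f_b$ is also bounded in $C^5$ outside any ball about the origin, uniformly in $t$.

The operator $\cA$ makes sense for both reference families. It is given by $\cA v=\partial_\nu\phi_1-\ep\,\partial_\nu\phi_2$, where the $\phi_i$ solve the elliptic problem with $-\Delta_\Gamma v$ in place of $H$. To this formula and to the interface conditions one has to add terms of order at most one in $v$. Their coefficients are formed from the curvature and the potentials of the reference surface, and they obey scale-invariant bounds. In what follows, all functions are continuous in $(t,x)$.

\begin{proposition}\label{schauder}
Let $1<\gamma<2$, $0<\alpha<1$, and $t_0<t_1<0$. On either reference family, the problem $\partial_tv+\cA v=f$, $v(t_0)=v_0$, with $v_0\in C^{4+\alpha}_\gamma$ and $f$ bounded in $C^{1+\alpha}_{\gamma-3}$, has a unique solution on $[t_0,t_1]$ which is bounded in $C^{4+\alpha}_\gamma$. With a constant independent of $t_0,t_1$,
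\begin{equation}\label{apriori}
\sup_t\|v\|_{4+\alpha,\gamma}\lesssim\|v_0\|_{4+\alpha,\gamma}+\sup_t\|f\|_{1+\alpha,\gamma-3}+\sup_t\|v\|_{0,\gamma}.
\end{equation}
\end{proposition}
\begin{proof}
{\bf (a)} For a flat interface, elimination of the $\phi_i$ gives the operator $\partial_t+\kappa^{-1}\Lambda^3$. On a unit time interval its solution operator maps initial data in $C^{4+\alpha}$ and sources in $L_\infty(C^{1+\alpha})$ to $L_\infty(C^{4+\alpha})$. This follows from the kernel bounds as in step (b) of Proposition~\ref{drift}.

Fix $(t,x)$ and let $d=\vartheta\rho(t,x)$ with $\vartheta$ small. Consider the cylinder of radius $d$ about $x$ over $[t-d^3,t]\cap[t_0,t_1]$. After scaling by $d$, the reference family is $O(\vartheta)$-close there to a plane at rest. We flatten it, multiply $v$ and $\phi_i$ by cut-offs in space and time, and apply the flat estimate. The errors of top order carry a factor $O(\vartheta)$, and all others are of lower order. By Proposition~\ref{ell}, $\|\phi_i\|_{2+\alpha',\gamma-2}\lesssim\|v\|_{4+\alpha',\gamma}$ for $\alpha'=\alpha$ and for $\alpha'=\alpha/2$. Taking the supremum of the top seminorms over all cylinders, we get
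$$\sup_t\|v\|_{4+\alpha,\gamma}\le C\vartheta\sup_t\|v\|_{4+\alpha,\gamma}+C_\vartheta\big(\|v_0\|_{4+\alpha,\gamma}+\sup_t\|f\|_{1+\alpha,\gamma-3}+\sup_t\|v\|_{4+\alpha/2,\gamma}\big).$$
Absorption and interpolation give \eqref{apriori}.

\step{b} The equation implies
\begin{equation}\label{vt}
|\partial_tv|\lesssim\rho^{\gamma-3}\big(\|v\|_{4+\alpha,\gamma}+\|f\|_{1+\alpha,\gamma-3}\big).
\end{equation}
Since $\rho^{-3}\le1/|t|$, Gronwall's lemma removes the last term in \eqref{apriori} at the cost of a constant depending on $t_0/t_1$. This proves uniqueness. On the closed surfaces $\Gamma_b(t)$, $\cA(t)$ is a smooth family of pseudo-differential operators with principal symbol $\kappa^{-1}|\xi|^3$. So smooth data have smooth solutions, and general data are treated by approximation. Solutions on $\Gamma_*$ are obtained as limits of solutions on parabolic blow-ups of $\Gamma_b$. Indeed, the coefficients converge by \eqref{ub}, and the limits of the $\phi_i$ are identified by the uniqueness in Proposition~\ref{ell}.
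\end{proof}

Let $X$ be the closure of $C_c^\infty(\Sigma_*)$ in $C^{4+1/4}_{7/4}(\Sigma_*)$. It contains $C^{4+1/2}_\gamma$ for every $\gamma<7/4$. For $0<\theta<1$, we solve the homogeneous problem on $\Gamma_*$ with $v(-1)=v_0$ and put
$$(\cT v_0)(x)=\theta^{-1/3}v(-\theta,\theta^{1/3}x).$$
Proposition~\ref{schauder}, used with both pairs of exponents, shows that $\cT$ is a bounded operator on $X$.

\begin{proposition}\label{dich}
There are $\theta\in(0,1)$, $\gamma\in(1,3/2)$, and a $\cT$-invariant splitting $X=X_s\oplus X_u$ with $\dim X_u<\infty$, such that the spectrum of $\cT$ on $X_s$ lies strictly inside, and that on $X_u$ strictly outside, the circle of radius $\theta^{(\gamma-1)/3}$.
\end{proposition}
\begin{proof}
By scaling and \eqref{apriori},
$$|\cT v_0|_X\le C\theta^{1/4}\Big(|v_0|_X+\sup_{-1\le t\le-\theta}\|v\|_{0,7/4}\Big),$$
with $C$ independent of $\theta$. The supremum is at most $C|v_0|_X+[v_0]$. Here $[v_0]$ is the supremum of $\rho^{-7/4}|v|$ over a fixed large ball, plus that of $\rho^{-7/4}|v(t)-v_0|$, taken along normal trajectories, outside this ball. By \eqref{vt} the latter quantity is $\le C_\theta\rho^{-3}|v_0|_X$. So the Arzel\`a--Ascoli theorem shows that the unit ball of $X$ is totally bounded in the seminorm $[\,\cdot\,]$.

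Consequently its image under $\cT$ is covered by finitely many balls of radius $C\theta^{1/4}$. By Nussbaum's formula \cite{Nus70}, the essential spectral radius of an operator is at most such a covering radius. We choose $\theta$ with $C\theta^{1/4}<\theta^{1/6}$. Then the spectrum outside the circle of radius $\theta^{1/6}$ consists of finitely many eigenvalues of finite algebraic multiplicity, and all but finitely many $\gamma\in(1,3/2)$ will do.
\end{proof}

\section{Closed interfaces and blow-up}
In this section we solve \eqref{nonlin} up to the singular time. We fix $\theta$ and $\gamma$ as in Proposition~\ref{dich}, and $\alpha=1/2$. By density there is a space $Z\subset C_c^\infty(\Sigma_*)$ with $X=X_s\oplus Z$. We also choose points $x_1,\dots,x_n\in\Sigma_*$, $n=\dim X_u$, such that no nonzero element of $X_u$ vanishes at all of them. On a given time interval we write
$$\|v\|_{\mathbb E}=\sup_t\|v\|_{4+\alpha,\gamma},\qquad\|f\|_{\mathbb F}=\sup_t\|f\|_{1+\alpha,\gamma-3}.$$

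\begin{proposition}\label{inverse}
There is $C$ such that, for all small $T>0$ and all $f$ on $[-T,0)$ with $\|f\|_{\mathbb F}<\infty$, the problem
\begin{equation}\label{bvp}
\partial_tv+\cA v=f\ \text{ on }\Gamma_b(t),\qquad v(-T,T^{1/3}\,\cdot\,)\in Z,
\end{equation}
has a unique solution with $\|v\|_{\mathbb E}<\infty$, and $\|v\|_{\mathbb E}\le C\|f\|_{\mathbb F}$.
\end{proposition}
\begin{proof}
{\bf (a)} We consider \eqref{bvp} on $[-T,-T')$, where $0\le T'\le T^2$. If $T'>0$ we add the terminal conditions
\begin{equation}\label{terminal}
v(-T',T'^{1/3}x_i)=0,\qquad i=1,\dots,n .
\end{equation}
We claim that $\|v\|_{\mathbb E}\le C\|f\|_{\mathbb F}$ for small $T$, uniformly in $T$ and $T'$.

If not, there are $T_j\to0$, $T_j'$, and solutions with $\|v_j\|_{\mathbb E}=1$ and $\|f_j\|_{\mathbb F}\to0$. All norms on $Z$ are equivalent. So \eqref{apriori} yields points at which $|v_j|\gtrsim\rho^\gamma$; let $\rho_j$ be the value of $\rho$ there. The initial datum vanishes where $\rho^3\gg T_j$, and there \eqref{vt} gives $|v_j|\lesssim T_j\rho^{\gamma-3}$. Hence $T_j'\le\rho_j^3\lesssim T_j$.

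A subsequence of $\rho_j^{-\gamma}v_j(\rho_j^3t,\rho_jx)$ converges locally to a solution $v$ of the homogeneous problem on $\Gamma_*$, as in step (b) of Proposition~\ref{schauder}. It satisfies $\|v\|_{\mathbb E}\le1$. It is not identically zero, even if the chosen points tend to $t=0$, since \eqref{vt} gives a Lipschitz bound in time where $\rho\asymp1$. As $T_j'/T_j\to0$, after one more scaling its time interval is $[-1,0)$, $(-\infty,-1]$, or $(-\infty,0)$.

Let $v^{(l)}=\theta^{-l/3}v(-\theta^l,\theta^{l/3}\,\cdot\,)$ for those integers $l$ for which this is defined. Then $v^{(l+1)}=\cT v^{(l)}$ and $|v^{(l)}|_X\lesssim\theta^{l(\gamma-1)/3}$. By Proposition~\ref{dich}, all $v^{(l)}$ lie in $X_s$ if the interval reaches $0$, and they all lie in $X_u$ if it reaches $-\infty$.
\begin{itemize}
\item On $[-1,0)$ we get $v^{(0)}\in X_s\cap Z=\{0\}$.
\item On $(-\infty,-1]$, $v^{(0)}\in X_u$ vanishes at the points $x_i$. So $v^{(0)}=0$, and all $v^{(l)}$ vanish because $\cT$ is invertible on $X_u$.
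\item On $(-\infty,0)$ we get $v^{(l)}\in X_s\cap X_u=\{0\}$ for all $l$.
\end{itemize}
In each case forward uniqueness gives $v=0$, a contradiction.

\step{b} Let $T'>0$. By (a), the linear map which sends an initial value in $Z$ to the $n$ values in \eqref{terminal} is injective for $f=0$. Hence it is bijective, and \eqref{bvp}--\eqref{terminal} is solvable for every $f$. Letting $T'\to0$ gives existence on $[-T,0)$. Uniqueness and the bound are the case $T'=0$ of (a).
\end{proof}

\noindent
{\bf Proof of Theorem \ref{thm2}.}
Let $\cS$ be the solution operator of \eqref{bvp}. For small $\varrho>0$ let $\chi_\varrho=\chi(\cdot/\varrho)$, with $\chi$ as in \eqref{ub}. Since $\gamma<3/2$, we have $\|\chi_\varrho f_b\|_{\mathbb F}\lesssim\varrho^{1/4}$ for $T\le\varrho^3$. Define $v_1$ by $\partial_tv_1=(1-\chi_\varrho)f_b$ and $v_1(-T)=0$. Then $\|v_1\|_{\mathbb E}+\|\cA v_1\|_{\mathbb F}\le C_\varrho T$. We choose first $\varrho$ and then $T$ small. By \eqref{quad} and Proposition~\ref{inverse}, the map
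$$v\mapsto v_1+\cS\big(\chi_\varrho f_b-\cA v_1+N(\cdot,v)\big)$$
is a contraction of a small ball in $\mathbb E$. Its fixed point solves \eqref{nonlin} on $[-T,0)$ and satisfies
\begin{equation}\label{final}
|\nabla^jv|\le c_2\,\rho^{\gamma-j}\quad(0\le j\le4),\qquad|\partial_tv|\lesssim\rho^{\gamma-3},
\end{equation}
where $c_2$ is as small as we wish. The corresponding surfaces $\Gamma(t)$ are embedded spheres and form a classical solution. By \cite[Theorem 4.1]{PrSi16a}, solutions of this regularity are unique and smooth after the initial time. We take $\Gamma_0=\Gamma(-T/2)$; a shift of time then gives the notation of the theorem.

Since $\gamma>1$, assertion (a) follows from \eqref{final}. In particular, the solution cannot be continued. By \eqref{final} and the bound in $C^{4+\alpha}$, $v(t)$ converges in $C^4$ away from the origin as $t\to0$. The limit surface is a normal graph over $\Gamma_\infty$ with height $O(|x|^\gamma)$ and slope $O(|x|^{\gamma-1})$. This proves (b).

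The profile of $\Sigma_*$ is a smooth embedded arc from the axis to infinity. Inside a large ball it can be deformed into a graph by a smooth isotopy. Hence there is a bi-Lipschitz map $\Phi$ of $\R^3$ which takes the cone to $\Sigma_*$ and which, outside a ball, is a vertical displacement tending to zero in $C^1$ at infinity. The maps $|t|^{1/3}\Phi(\cdot/|t|^{1/3})$ all have the same bi-Lipschitz constant. After cutting off the displacement as in the definition of $\Gamma_b$, they take $\Gamma_\infty$ to $\Gamma_b(t)$ and fix $\partial\Omega$. We compose them with the Hanzawa transforms of $v(t)$, whose gradients are uniformly close to the identity by \eqref{final}, also for $t=0$. So every $\Gamma(t)$, the last one included, is the image of $\Gamma_\infty$ under a bi-Lipschitz homeomorphism of $\bar\Omega$ with uniform constants. This proves (c). \hfill$\square$

\begin{thebibliography}{99}

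\bibitem{Aag10}
L.~K. Aagesen et al.
\newblock Universality and self-similarity in pinch-off of rods by bulk diffusion.
\newblock {\em Nature Physics}, 6:796--800, 2010.

\bibitem{AgPa25}
S.~Agrawal and N.~Patel.
\newblock Self-similar solutions to the Hele-Shaw problem with surface tension.
\newblock {\em arXiv:2507.19443}, 2025.

\bibitem{AnVe97}
S.~B. Angenent and J.~J.~L. Vel\'azquez.
\newblock Degenerate neckpinches in mean curvature flow.
\newblock {\em J. Reine Angew. Math.}, 482:15--66, 1997.

\bibitem{CCFG13}
\'A.~Castro, D.~C\'ordoba, C.~Fefferman, and F.~Gancedo.
\newblock Breakdown of smoothness for the Muskat problem.
\newblock {\em Arch. Ration. Mech. Anal.}, 208(3):805--909, 2013.

\bibitem{CHN26}
K.~Chen, R.~Hu, and Q.-H. Nguyen.
\newblock Schauder-type estimates and log-critical well-posedness for the two-phase Muskat problem with surface tension.
\newblock {\em arXiv:2606.12388}, 2026.

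\bibitem{EsSi98}
J.~Escher and G.~Simonett.
\newblock A center manifold analysis for the Mullins-Sekerka model.
\newblock {\em J. Differential Equations}, 143(2):267--292, 1998.

\bibitem{FJM26}
N.~Fusco, V.~Julin, and M.~Morini.
\newblock Consistency and asymptotic regularity for the Mullins-Sekerka flat flow in 3D.
\newblock {\em arXiv:2612.22780}, 2026.

\bibitem{Kap90}
N.~Kapouleas.
\newblock Complete constant mean curvature surfaces in Euclidean three-space.
\newblock {\em Ann. of Math. (2)}, 131(2):239--330, 1990.

\bibitem{KiSt80}
D.~Kinderlehrer and G.~Stampacchia.
\newblock {\em An introduction to variational inequalities and their applications}.
\newblock Academic Press, New York, 1980.

\bibitem{Lam32}
H.~Lamb.
\newblock {\em Hydrodynamics}.
\newblock Cambridge University Press, sixth edition, 1932.

\bibitem{LeZh24}
T.-K. Lee and X.~Zhao.
\newblock Closed mean curvature flows with asymptotically conical singularities.
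\newblock {\em arXiv:2405.15577}, 2024.

\bibitem{LSW63}
W.~Littman, G.~Stampacchia, and H.~F. Weinberger.
\newblock Regular points for elliptic equations with discontinuous coefficients.
\newblock {\em Ann. Scuola Norm. Sup. Pisa (3)}, 17:43--77, 1963.

\bibitem{MDM19}
L.~C. Morrow, M.~C. Dallaston, and S.~W. McCue.
\newblock Interfacial dynamics and pinch-off singularities for axially symmetric Darcy flow.
\newblock {\em arXiv:1907.09066}, 2019.

\bibitem{Mus34}
M.~Muskat.
\newblock Two fluid systems in porous media. The encroachment of water into an oil sand.
\newblock {\em Physics}, 5:250--264, 1934.

\bibitem{Ngu20}
H.~Q. Nguyen.
\newblock On well-posedness of the Muskat problem with surface tension.
\newblock {\em Adv. Math.}, 374:107344, 2020.

\bibitem{Nus70}
R.~D. Nussbaum.
\newblock The radius of the essential spectrum.
\newblock {\em Duke Math. J.}, 37:473--478, 1970.

\bibitem{PrSi16a}
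J.~Pr\"uss and G.~Simonett.
\newblock On the Muskat problem.
\newblock {\em arXiv:1606.03683}, 2016.

\bibitem{PrSi16}
J.~Pr\"uss and G.~Simonett.
\newblock {\em Moving interfaces and quasilinear parabolic evolution equations}, volume 105 of {\em Monographs in Mathematics}.
\newblock Birkh\"auser, 2016.

\bibitem{Sto22}
M.~Stolarski.
\newblock Closed Ricci flows with singularities modeled on asymptotically conical shrinkers.
\newblock {\em arXiv:2202.03386}, 2022.

\bibitem{WaYa26}
L.~Wan and J.~Yang.
\newblock Self-similar solutions of the three-dimensional Muskat problem with surface tension.
\newblock {\em arXiv:2608.00430}, 2026.

\bibitem{Whe26}
G.~Wheeler.
\newblock Pinchoff by surface diffusion.
\newblock {\em arXiv:2608.21882}, 2026.

\end{thebibliography}
\end{document}
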